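\documentclass[11pt]{amsart}

\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\setZ}{\mathbb Z}
\newcommand{\setN}{\mathbb N}
\newcommand{\setQ}{\mathbb Q}
\newcommand{\calD}{\mathcal D}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rr}{r}
\DeclareMathOperator{\Mat}{M}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Homeo}{Homeo}
\newcommand{\E}{\operatorname{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{repeatedmaintheorem}{Theorem~\ref{thm:main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
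\numberwithin{equation}{section}

\newcommand{\MainTheoremStatement}{%
Let \(Q\) be the rank completion associated with any rank ring and any
factor sequence.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Every strongly continuous representation of \(\GL(Q)\), or of
\((Q,+)\), on a Banach space not containing \(\ell^1\) is trivial.
\item The group \(\GL(Q)\) is extremely amenable.
\end{enumerate}}

\title[Banach representations and amenability of rank completions]
{Banach Representations and Extreme Amenability of Unit Groups of
Sylvester Rank Completions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 22A25; Secondary 16E50, 43A07, 46B03}
\keywords{Sylvester matrix rank function, rank-metric completion,
exotic group, Rosenthal space, tame function, extreme amenability}

\begin{document}

\begin{abstract}
Let \(Q\) be the rank completion of a block-diagonal system of matrix rings
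over a unital ring with a Sylvester matrix rank function. Jiang showed that
\(\GL(Q)\) and \((Q,+)\) have no nontrivial strongly continuous unitary
representation. We prove that they have no nontrivial strongly continuous
representation on any Banach space not containing \(\ell^1\). The same holds
for the unit group of every non-discrete irreducible continuous ring.
In particular, there is an abelian Polish group on which all tame functions
are constant, which answers a question of Glasner and Megrelishvili.
We also prove that \(\GL(Q)\) is extremely amenable for every coefficient
ring. For the field of rational numbers this solves a problem of Schneider
and Thom.
\end{abstract}

\maketitle

\section{Introduction}

Fix a unital ring \(R\) with a Sylvester matrix rank function, and an
unbounded sequence \(\mu=(n_k)_{k\geq1}\) of positive integers, each dividing
the next. Repeating a matrix along the diagonal embeds \(\Mat_{n_k}(R)\) in
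\(\Mat_{n_{k+1}}(R)\) without changing its normalized rank. We write \(Q\)
for the completion of the direct limit in the rank metric, and \(\GL(Q)\)
for its group of units. When \(R\) is a field \(F\), the ring \(Q\) is
von Neumann's continuous ring \(\mathcal M_F\); see \cite{Halperin}.

A topological group is \emph{exotic} if it has no nontrivial strongly
continuous unitary representation. The first examples are due to Herer and
Christensen \cite{HererChristensen}. Carderi and Thom \cite{CarderiThom}
proved that \(\GL(\mathcal M_F)\) is exotic and extremely amenable for finite
\(F\). Schneider and Thom \cite{SchneiderThom} extended exoticness to the unit
groups of all non-discrete irreducible continuous rings. Jiang
\cite[Theorems~4.4 and~5.1]{Jiang} then showed that \(\GL(Q)\) and \((Q,+)\)
are exotic for every \(R\). These proofs use characters or the spectral
theorem, and so are tied to Hilbert space.

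Hilbert spaces lie at the bottom of a hierarchy studied by Glasner and
Megrelishvili \cite{GMRosenthal,GMAffine}. It continues with reflexive spaces
and Asplund spaces, and ends with \emph{Rosenthal spaces}, those containing no
isomorphic copy of \(\ell^1\). The group \(\Homeo_+[0,1]\) has no nontrivial
isometric representation on a reflexive space \cite{Megrelishvili2001}, or even
on an Asplund space \cite{GMAlgebras}, but it embeds in the isometry group of a
Rosenthal space. Glasner and Megrelishvili asked whether every Polish group has
such an embedding \cite[Question~7.10]{GMAffine}; see also
\cite[Question~7.6]{GMMore}. The closest result we know is due to Ibarluc\'ia
\cite{Ibarlucia}: on the isometry group of the Urysohn sphere, every tame
function which is also Roelcke uniformly continuous is constant.

A second question concerns amenability. Jiang \cite[Theorem~7.3]{Jiang} proved
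that \(\GL(Q)\) is extremely amenable if \(R\) is locally finite, and showed
that this is exactly the case in which all the discrete groups \(\GL_n(R)\) are
amenable. Whether \(\GL(\mathcal M_{\setQ})\) is amenable is
\cite[Problem~6.1]{SchneiderThom}, and was left open in \cite{Jiang}.

We answer both questions, with no hypothesis on \(R\).

\begin{repeatedmaintheorem}
\MainTheoremStatement
\end{repeatedmaintheorem}

The representations in (1) need not be isometric or bounded. The proof uses only
a unital homomorphism into \(Q\) from the infinite tensor power \(\calD\) of
\(\Mat_2(\setZ)\), and the density of the elementary matrices. It therefore also
extends the theorem of Schneider and Thom from Hilbert spaces to Rosenthal
spaces; see Theorem~\ref{thm:continuous-rings}.

As in \cite{Jiang}, we start from an estimate for additive groups of integer
matrices, but the estimate is of a different kind. Rosenthal's
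\(\ell^1\)-theorem allows us to exchange an invertible matrix for one of smaller
rank, at almost no cost in the representation. Iterating this, and using a
theorem of Pisier, we find \emph{invertible} elements of \(\calD\) that almost
preserve a given matrix coefficient (Corollary~\ref{cor:null-units}). We use
these units to move a subgroup \(pQ+Qq\) of small rank, one step at a time, until
averaging over it makes the coefficient almost invariant under a prescribed
element of \(Q\). Since the subgroup stays small, the coefficient is constant.

For (2), we show that finitely many matrices \(g_i\in\GL_n(R)\) admit an
invertible matrix \(X\) and permutation matrices \(P_i\) such that
\((1\otimes g_i)X\) is close in rank to \(P_iXP_i^{-1}\)
(Lemma~\ref{lem:intertwiner}). This is a finite analogue of Fell's absorption
principle, and \(X\) is a truncated series over a free group, modelled on the
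Poincar\'e series in the usual proof of Hilbert's Theorem~90. The uniform measure
on the double coset of \(X\) under the permutation matrices is then almost
invariant. Unlike (1), this conclusion fails for some continuous rings, by work
of Schneider \cite{SchneiderIMRN}.

If \(R\) is countable, then \((Q,+)\) is an abelian Polish group without
nontrivial Rosenthal representations. Ferri and Galindo \cite{FerriGalindo}
showed that \(c_0\) does not embed in the isometry group of a reflexive space,
but we know of no earlier nontrivial abelian group all of whose reflexive
representations are trivial; compare the problems in \cite{Megrelishvili2007}.

Section~\ref{sec:preliminaries} fixes notation and records the results we quote.
Section~\ref{sec:estimates} contains the integer-matrix estimates, and
Section~\ref{sec:additive} applies them to the additive group and the unit group.
Amenability is proved in Section~\ref{sec:amenability}.
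Section~\ref{sec:applications} treats continuous rings, tame functions, and
examples.

\section{Preliminaries}\label{sec:preliminaries}

We put \(\setN=\{1,2,\ldots\}\). For a set \(X\), let \(\Prob(X)\) be the set of
finitely supported probability measures on \(X\).

\subsection{Sylvester matrix rank functions and completions}

A \emph{rank ring} is a unital ring \(R\) together with a Sylvester matrix rank
function. This is a nonnegative function \(\rk\) on rectangular matrices over
\(R\) such that \(\rk(0)=0\), \(\rk(1)=1\), and
\begin{gather*}
 \rk(AB)\leq\min\{\rk(A),\rk(B)\},\\
 \rk\begin{pmatrix}A&C\\0&B\end{pmatrix}\geq\rk(A)+\rk(B)=\rk\diag(A,B).
\end{gather*}
The rank is subadditive, is unchanged by invertible factors, and is at most the
number of nonzero rows or of nonzero columns. We give \(R\) the topology of the
pseudometric \(\rk(x-y)\), and put \(\rk_n=\frac1n\rk\) on \(\Mat_n(R)\).

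A \emph{factor sequence} is a sequence \(\mu=(n_k)\) as in the introduction.
The completion \(Q\) is a rank ring with a complete metric \(d(x,y)=\rk(x-y)\),
which is bi-invariant on \(\GL(Q)\). It comes with unital homomorphisms
\(\iota_k:\Mat_{n_k}(R)\to Q\) such that
\[
 \rk(\iota_k(X))=\rk_{n_k}(X),\qquad
 \iota_\ell(1_{n_\ell/n_k}\otimes X)=\iota_k(X)\quad(\ell\geq k);
\]
see \cite[Section~2]{Jiang}. Let \(\GL_\mu(R)\) be the union of the groups
\(\iota_k(\GL_{n_k}(R))\). Let \(\E_\mu(R)\) be its subgroup generated by the
elements \(\iota_k(1+ae_{ij})\), where \(a\in R\) and \(i\neq j\).

\begin{proposition}[{\cite[Proposition~4.3]{Jiang}}]\label{prop:density}
The subgroups \(\E_\mu(R)\leq\GL_\mu(R)\) are dense in \(\GL(Q)\).
\end{proposition}

\subsection{Dyadic rank rings}

Let
\[
 \calD=\varinjlim_N\Mat_{2^N}(\setZ)=\bigotimes_{i\in\setN}\Mat_2(\setZ).
\]
For \(x\in\Mat_{2^N}(\setZ)\), let \(\rr(x)\) be \(2^{-N}\) times the rank of
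\(x\) over \(\setQ\). We give \(\calD\) the metric \(\rr(x-y)\). For
\(J\subseteq\setN\), let \(\calD_J\) be the subring generated by the tensor
factors indexed by \(J\). Subrings belonging to disjoint sets commute. If \(J\) is
infinite, then \(\calD_J\) is isometrically isomorphic to \(\calD\). We abbreviate
\(\calD_{\{N+1,N+2,\ldots\}}\) to \(\calD_{>N}\).

\begin{definition}
A rank ring \(S\) is \emph{dyadic} if there is a unital ring homomorphism
\(\calD\to S\).
\end{definition}

We fix such a homomorphism and omit it from the notation. The diagonal matrix
units \(e_{jj}\) of \(\Mat_{2^N}(\setZ)\) are equivalent orthogonal idempotents
with sum \(1\), so each has rank \(2^{-N}\) in \(S\). The Smith normal form then
gives
\begin{equation}\label{eq:rank-comparison}
 \rk(x)\leq\rr(x)\qquad(x\in\calD).
\end{equation}

The next lemma also follows from the uniqueness theorem of \cite{JiangBratteli}.
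We include a direct proof, in the spirit of \cite{Halperin}.

\begin{lemma}\label{lem:dyadic}
The completion \(Q\) is dyadic.
\end{lemma}

\begin{proof}
Call a homomorphism \(\Mat_{2^j}(\setZ)\to\Mat_n(\setZ)\) \emph{standard} if,
after a permutation of the basis, it has the form
\(X\mapsto\diag(X,\ldots,X,0)\) with a zero block of size less than \(2^j\).
Choose \(k_1<k_2<\cdots\) with \(m_j:=n_{k_j}\geq4^j\). We construct standard
maps \(\psi_j:\Mat_{2^j}(\setZ)\to\Mat_{m_j}(\setZ)\), starting from any standard
\(\psi_1\).

The amplification of \(\psi_j\) to size \(m_{j+1}\) consists of copies of \(X\)
and a zero block of relative size less than \(2^j/m_j\). Group the copies in
pairs, leaving at most one over. Let \(\Mat_{2^{j+1}}(\setZ)\) act on each pair in
the natural way, and fill the remaining coordinates with as many further copies of
its natural representation as possible. This defines a standard map
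\(\psi_{j+1}\). The matrix \(\psi_{j+1}(\diag(X,X))\) differs from the
amplification of \(\psi_j(X)\) only on the remaining coordinates. Their proportion
is at most
\[
 2^j/m_j+2^j/m_{j+1}\leq2^{1-j}.
\]
Hence \(\iota_{k_j}(\psi_j(x))\) converges in \(Q\) for every \(x\in\calD\). The
limit is a ring homomorphism. It is unital because
\(d(\iota_{k_j}(\psi_j(1)),1)\leq2^{-j}\).
\end{proof}

\subsection{Representations on Rosenthal spaces}

A \emph{representation} of a group on a Banach space \(V\) is a homomorphism
\(\sigma\) into the group of bounded invertible operators on \(V\). It is
\emph{strongly continuous} if all orbit maps are norm continuous. For a finitely
supported probability measure \(\alpha\) on the group, put
\(\sigma(\alpha)=\sum_x\alpha(x)\sigma(x)\). If the group is abelian and \(\sigma\)
is isometric, these operators are commuting contractions.

By the \(\ell^1\)-theorem of Rosenthal \cite{Rosenthal}, and of Dor \cite{Dor} for
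complex scalars, \(V\) is a Rosenthal space if and only if every bounded sequence
in \(V\) has a weakly Cauchy subsequence. This condition is unaffected by
restriction of scalars, so we take all Banach spaces to be real. We use it in the
following form.

\begin{lemma}\label{lem:blocks}
Let \((\xi_m)_{m\in\setN}\) be a bounded sequence in a Rosenthal space, and let
\(\varepsilon>0\). There are disjoint nonempty finite sets \(I,J\subseteq\setN\)
and measures \(\lambda\in\Prob(I)\), \(\lambda'\in\Prob(J)\) such that
\[
 \Bigl\|\sum_{m\in I}\lambda(m)\xi_m-\sum_{m\in J}\lambda'(m)\xi_m\Bigr\|
 <\varepsilon.
\]
\end{lemma}

\begin{proof}
If \((\xi_{m_j})\) is a weakly Cauchy subsequence, then
\(\xi_{m_{2j}}-\xi_{m_{2j+1}}\) tends weakly to zero. By Mazur's theorem, some
convex combination of these differences has norm less than \(\varepsilon\).
\end{proof}

\begin{theorem}[Pisier \cite{Pisier}; see also \cite{Bourgain}]\label{thm:pisier}
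If \(V\) is a Rosenthal space and \(\Omega\) is a probability space, then the
Bochner space \(L^2(\Omega;V)\) is a Rosenthal space.
\end{theorem}

In particular, finite powers of a Rosenthal space are Rosenthal spaces.

\begin{lemma}\label{lem:renorm}
Let \(S\) be a dyadic rank ring. Every strongly continuous representation
\(\sigma\) of \((S,+)\) on a Banach space is isometric for an equivalent norm.
\end{lemma}

\begin{proof}
There are \(N\) and \(C\) such that \(\|\sigma(x)\|\leq C\) whenever
\(\rk(x)\leq2^{-N}\). Otherwise there would be a sequence \(x_n\to0\) with
\(\|\sigma(x_n)\|\to\infty\), contrary to the uniform boundedness principle.
Every \(x\in S\) is the sum of the \(2^N\) elements \(xe_{jj}\), each of rank at
most \(2^{-N}\). So \(\sigma\) is uniformly bounded, and
\(\xi\mapsto\sup_x\|\sigma(x)\xi\|\) is an equivalent invariant norm.
\end{proof}

\section{Displacement estimates for integer matrix groups}\label{sec:estimates}

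Every unit of \(\calD\) is at distance \(1\) from zero. We show that in a Rosenthal
representation of the additive group, some units nevertheless behave as if they
were close to zero.

Partition \(\setN\setminus\{1\}\) into infinite sets \(K,J_0,J_1,J_2,\ldots\).
Let \(s_m\) and \(w_m\) be the matrices
\[
 \begin{pmatrix}1&0\\0&-1\end{pmatrix}
 \qquad\text{and}\qquad
 \begin{pmatrix}0&1\\1&0\end{pmatrix},
\]
placed in the \(m\)-th tensor factor of \(\calD_K\). For a nonempty finite set
\(I\subseteq\setN\), put
\[
 p_I=\frac12\Bigl(1-\prod_{i\in I}s_i\Bigr).
\]
This is a diagonal idempotent with integer entries, and \(\rr(p_I)=1/2\).
Use the first tensor factor to write \(\calD=\Mat_2(\calD_{>1})\). For
\(m\in\setN\), define additive maps \(X_I:\calD_{J_0}\to\calD\) and
\(Y_m:\calD_{J_m}\to\calD\) by
\[
 X_I(a)=\begin{pmatrix}a&0\\p_Ia&0\end{pmatrix},\qquad
 Y_m(b)=\begin{pmatrix}0&b\\0&w_mb\end{pmatrix}.
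\]

\begin{lemma}\label{lem:exchange}
Let \(a\in\calD_{J_0}\) and \(b\in\calD_{J_m}\).
\begin{enumerate}[label=\textup{(\alph*)}]
\item If \(m\in I\) and \(a,b\) are units, then \(X_I(a)+Y_m(b)\) is a unit of
\(\calD\).
\item If \(m\notin I\), then
\[
 \rr\bigl(X_I(a)+Y_m(b)\bigr)
 \leq\frac{\rr(a)}2+\frac{\rr(b)}2-\frac{\rr(a)\rr(b)}8.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write \(p=p_I\) and \(w=w_m\). Then
\[
 X_I(a)+Y_m(b)=\begin{pmatrix}1&1\\p&w\end{pmatrix}
 \begin{pmatrix}a&0\\0&b\end{pmatrix}.
\]

(a) Here \(pw=w(1-p)\), so \(z=w-p\) satisfies \(z^2=1-w+p=1-z\). Thus \(z\) is a
unit, and hence so are both factors above.

(b) Let \(W_0\) be the rational tensor space on which the factors of \(\calD_K\)
indexed by \(I\cup\{m\}\) act. Let \(W_1\) and \(W_2\) be finite-dimensional
rational tensor spaces carrying \(a\) and \(b\). Denote the graphs of \(p\) and
\(w\) by \(G_p,G_w\subseteq W_0\oplus W_0\). The column space of
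\(X_I(a)+Y_m(b)\) in \((W_0\oplus W_0)\otimes W_1\otimes W_2\) is
\[
 (G_p\otimes aW_1\otimes W_2)+(G_w\otimes W_1\otimes bW_2).
\]
The two summands have relative dimensions \(\rr(a)/2\) and \(\rr(b)/2\), and both
contain \((G_p\cap G_w)\otimes aW_1\otimes bW_2\). Since \(p\) and \(w\) act on
different tensor factors, their common fixed space has dimension
\(\frac14\dim W_0\). So \(G_p\cap G_w\) has relative dimension at least \(1/8\)
in \(W_0\oplus W_0\), and the bound follows.
\end{proof}

Lemma~\ref{lem:blocks} lets us pass from case (a) to case (b) while hardly
changing a given vector. The resulting gain in rank can be iterated.

\begin{proposition}\label{prop:average}
Let \(\sigma\) be a strongly continuous isometric representation of \((\calD,+)\)
on a Rosenthal space \(V\). For every \(\xi\in V\) and \(\varepsilon>0\), there is
\(\alpha\in\Prob(\GL(\calD))\) with \(\|\sigma(\alpha)\xi-\xi\|<\varepsilon\).
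\end{proposition}

\begin{proof}
Call \(\theta\in(0,1]\) \emph{admissible} if the following holds. For every
isometric representation \(\sigma\) of the abstract group \((\calD,+)\) on a
Rosenthal space, every vector \(\xi\), and every \(\varepsilon>0\), there are
\(\alpha\in\Prob(\GL(\calD))\) and \(\beta\in\Prob(\calD)\) with
\begin{equation}\label{eq:admissible}
 \int\rr\,d\beta\leq\theta,\qquad
 \|\sigma(\alpha)\xi-\sigma(\beta)\xi\|<\varepsilon.
\end{equation}
Clearly \(1\) is admissible. We claim that if \(\theta\) is admissible, then so is
\(\theta-\theta^2/8\).

Fix \(\sigma\), \(\xi\) and \(\varepsilon\). For each \(m\in\setN\), apply
admissibility to the representation \(\sigma\circ Y_m\) of
\(\calD_{J_m}\cong\calD\) and the vector \(\xi\). This gives
\(\alpha_m\in\Prob(\GL(\calD_{J_m}))\) and \(\beta_m\in\Prob(\calD_{J_m})\) such
that \(\int\rr\,d\beta_m\leq\theta\) and the vectors
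\[
 \xi_m=(\sigma\circ Y_m)(\alpha_m)\xi,\qquad
 \xi_m'=(\sigma\circ Y_m)(\beta_m)\xi
\]
satisfy \(\|\xi_m-\xi'_m\|<\varepsilon\). Choose \(I,J,\lambda,\lambda'\) for the
sequence \((\xi_m)\) by Lemma~\ref{lem:blocks}, and put
\[
 \zeta=\sum_{m\in I}\lambda(m)\xi_m,\qquad
 \zeta'=\sum_{m\in J}\lambda'(m)\xi'_m.
\]
Then \(\|\zeta-\zeta'\|<2\varepsilon\). Next apply admissibility to
\(\sigma\circ X_I\) and the vector \(\zeta\). This gives
\(\alpha_0\in\Prob(\GL(\calD_{J_0}))\) and \(\beta_0\in\Prob(\calD_{J_0})\) with
\(\int\rr\,d\beta_0\leq\theta\) and
\[
 \|(\sigma\circ X_I)(\alpha_0)\zeta-(\sigma\circ X_I)(\beta_0)\zeta\|
 <\varepsilon.
\]

Let \(\alpha\) be the law of \(X_I(a)+Y_m(b)\), where \(m\) has law \(\lambda\)
and, given \(m\), the elements \(a\) and \(b\) are independent with laws
\(\alpha_0\) and \(\alpha_m\). Define \(\beta\) in the same way from \(\lambda'\),
\(\beta_0\) and \(\beta_m\). Then
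\[
 \sigma(\alpha)\xi=(\sigma\circ X_I)(\alpha_0)\zeta,\qquad
 \sigma(\beta)\xi=(\sigma\circ X_I)(\beta_0)\zeta',
\]
so \(\|\sigma(\alpha)\xi-\sigma(\beta)\xi\|<3\varepsilon\).
By Lemma~\ref{lem:exchange}(a), the measure \(\alpha\) is supported on units. The
function \(s/2+t/2-st/8\) is affine and increasing in each variable on
\([0,1]^2\). Since \(J\cap I=\varnothing\), Lemma~\ref{lem:exchange}(b) and
independence give \(\int\rr\,d\beta\leq\theta-\theta^2/8\). This proves the claim.

The iterates of \(\theta\mapsto\theta-\theta^2/8\) decrease to zero, so there are
arbitrarily small admissible numbers. If \(\int\rr\,d\beta\leq\theta\), then
Markov's inequality gives
\[
 \|\sigma(\beta)\xi-\xi\|
 \leq\sup_{\rr(x)\leq\sqrt\theta}\|\sigma(x)\xi-\xi\|+2\sqrt\theta\,\|\xi\|.
\]
For strongly continuous \(\sigma\), the right side tends to zero with \(\theta\).
Together with \eqref{eq:admissible}, this proves the proposition.
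\end{proof}

We next pass from averages to individual elements. Let \(\sigma\) be an isometric
representation of an abelian group \(A\) on \(V\), and fix \(\xi\in V\) and
\(\eta\in V^*\) of norm at most \(1\). For \(\zeta\in V\) and \(z\in A\), put
\begin{equation}\label{eq:rho}
 \|\zeta\|_\eta=\sup_{y\in A}|\langle\sigma(y)\zeta,\eta\rangle|,\qquad
 \rho(z)=\|\sigma(z)\xi-\xi\|_\eta.
\end{equation}
The seminorm \(\|\cdot\|_\eta\) is \(\sigma\)-invariant and is dominated by the
norm. The function \(\rho\) is subadditive.

\begin{proposition}\label{prop:pointwise}
Suppose that \(V\) is a Rosenthal space. For every \(\varepsilon>0\) there is
\(\delta>0\) such that, for all \(\alpha\in\Prob(A)\),
\[
 \|\sigma(\alpha)\xi-\xi\|<\delta
 \quad\Longrightarrow\quad
 \int\rho\,d\alpha<\varepsilon.
\]
\end{proposition}

\begin{proof}
Suppose this fails for some \(\varepsilon\), and put \(\gamma=\varepsilon/10\).
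Choose \(\alpha_m\in\Prob(A)\), for \(m\in\setN\), with
\[
 \|\sigma(\alpha_m)\xi-\xi\|<2^{-m}\gamma,\qquad
 \int\rho\,d\alpha_m\geq\varepsilon.
\]
Write \(f(y)=\langle\sigma(y)\xi,\eta\rangle\). For each \(z\in A\), choose
\(y(z)\in A\) and \(c(z)\in\{\pm1\}\) such that
\[
 c(z)\bigl(f(y(z)+z)-f(y(z))\bigr)\geq\rho(z)/2.
\]
Let \(z_1,z_2,\ldots\) be independent random elements of \(A\), with laws
\(\alpha_1,\alpha_2,\ldots\), on a probability space \(\Omega\). The simple
functions
\[
 F_m=c(z_m)\,\sigma(y(z_m))\xi
\]
form a bounded sequence in \(L^2(\Omega;V)\). By Theorem~\ref{thm:pisier} and
Lemma~\ref{lem:blocks}, there are disjoint finite sets \(I,J\) and probability
measures \(\lambda,\lambda'\) on them such that
\begin{equation}\label{eq:random-blocks}
 \Bigl\|\sum_{m\in I}\lambda(m)F_m-\sum_{m\in J}\lambda'(m)F_m\Bigr\|<\gamma.
\end{equation}

Put \(z_I=\sum_{i\in I}z_i\), and define a functional of norm at most \(2\) on
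\(L^2(\Omega;V)\) by
\[
 \Phi(F)=\mathbb E\,\langle\sigma(z_I)F-F,\eta\rangle.
\]
Then
\[
 \Phi(F_m)=\mathbb E\bigl[c(z_m)\bigl(f(y(z_m)+z_I)-f(y(z_m))\bigr)\bigr].
\]
The variables \(z_i\) with \(i\in I\setminus\{m\}\) are independent of \(z_m\).
Integrating them out replaces \(\xi\) in the first term by
\(\prod_{i\in I\setminus\{m\}}\sigma(\alpha_i)\xi\), which is within \(\gamma\) of
\(\xi\). Therefore
\[
 \Phi(F_m)\geq\varepsilon/2-\gamma=4\gamma\quad(m\in I),\qquad
 |\Phi(F_m)|\leq\gamma\quad(m\notin I).
\]
Applying \(\Phi\) to the difference in \eqref{eq:random-blocks} gives
\(3\gamma\leq2\gamma\), a contradiction.
\end{proof}

\begin{corollary}\label{cor:null-units}
Let \(S\) be a rank ring, and let \(\sigma\) be a strongly continuous isometric
representation of \((S,+)\) on a Rosenthal space \(V\). Define \(\rho\) by
\eqref{eq:rho}. For any continuous additive maps
\(\varphi_1,\ldots,\varphi_n:\calD\to S\) and any \(\varepsilon>0\), there is
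\(u\in\GL(\calD)\) such that \(\rho(\varphi_i(u))<\varepsilon\) for all \(i\).
\end{corollary}

\begin{proof}
Choose \(\delta\) for \(\varepsilon/n\) by Proposition~\ref{prop:pointwise}. Apply
Proposition~\ref{prop:average} to the representation
\(\bigoplus_i\sigma\circ\varphi_i\) on \(V^n\), with the maximum norm, and to the
vector \((\xi,\ldots,\xi)\). We obtain \(\alpha\in\Prob(\GL(\calD))\) with
\(\|(\sigma\circ\varphi_i)(\alpha)\xi-\xi\|<\delta\) for all \(i\). Hence
\(\int\sum_i\rho(\varphi_i(u))\,d\alpha(u)<\varepsilon\), and some \(u\) in the
support of \(\alpha\) has the required property.
\end{proof}

\section{Representations of the additive group and the unit group}
\label{sec:additive}

Let \(S\) be a dyadic rank ring, and let \(\sigma\) be a strongly continuous
isometric representation of \((S,+)\) on a Rosenthal space \(V\). Fix \(\xi\in V\)
and \(\eta\in V^*\) of norm at most \(1\), and keep the notation \eqref{eq:rho}.
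For an additive subgroup \(H\leq S\), put
\[
 \|\zeta\|_H=\inf_{\nu\in\Prob(H)}\|\sigma(\nu)\zeta\|_\eta\qquad(\zeta\in V).
\]
This is a \(\sigma\)-invariant seminorm dominated by the norm; the triangle
inequality follows by convolving measures. Averaging over \(0,h,\ldots,(n-1)h\),
with \(h=z-z'\), and letting \(n\to\infty\) shows that
\begin{equation}\label{eq:mod-H}
 \|\sigma(z)\zeta-\sigma(z')\zeta\|_H=0
 \qquad\text{whenever }z-z'\in H.
\end{equation}
We use the subgroups
\[
 H(p,q)=pS+Sq\qquad(p,q\in S),
\]
whose elements have rank at most \(\rk(p)+\rk(q)\).

The next lemma moves \(H(p,q)\) so that it absorbs one more element, without losing
those it has already absorbed.

\begin{lemma}\label{lem:absorb}
Let \(p,q,a,b\in S\), let \(N\in\setN\), and let \(\varepsilon>0\). Suppose that
\(T\subseteq S\) is finite and
\[
 \|\sigma(t)\xi-\xi\|_{H(p,q)}<\varepsilon\qquad(t\in T).
\]
Then there is \(x\in\calD_{>N}\) such that \(H'=H(p+ax,q+xb)\) satisfies
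\[
 \|\sigma(t)\xi-\xi\|_{H'}<\varepsilon\qquad(t\in T\cup\{ab\}).
\]
\end{lemma}

\begin{proof}
Write \(\zeta_t=\sigma(t)\xi-\xi\). There are \(\gamma>0\) and measures
\(\nu_t\in\Prob(S\times S)\), for \(t\in T\), such that
\begin{equation}\label{eq:witness}
 \Bigl\|\int\sigma(pv+v'q)\zeta_t\,d\nu_t(v,v')\Bigr\|_\eta<\varepsilon-2\gamma.
\end{equation}
Let \(P\) be the union of their supports. For \((v,v')\in P\), define an additive
map \(\varphi_{v,v'}:\calD\to S\) by
\[
 \varphi_{v,v'}(x)=axv+v'xb.
\]
It is continuous by \eqref{eq:rank-comparison}.

Partition \(\{N+1,N+2,\ldots\}\) into infinite sets \(K,J_1,J_2,\ldots\). In
\(\calD_K\), consider the Jordan--Wigner matrices
\[
 c_m=s_1\cdots s_{m-1}e_{12}^{(m)},\qquad
 c_m'=s_1\cdots s_{m-1}e_{21}^{(m)}.
\]
Here \(s_i\) is \(\diag(1,-1)\) in the \(i\)-th factor of \(\calD_K\), and
\(e_{12}^{(m)},e_{21}^{(m)}\) are matrix units of the \(m\)-th factor. They satisfy
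the anticommutation relations
\[
 c_ic'_m+c'_mc_i=\delta_{im}.
\]
For each \(m\), apply Corollary~\ref{cor:null-units} to the finitely many maps
\(u\mapsto\varphi_{v,v'}(c_mu)\) on \(\calD_{J_m}\cong\calD\). We obtain
\(u_m\in\GL(\calD_{J_m})\) such that
\begin{equation}\label{eq:small-steps}
 \rho(\varphi_{v,v'}(c_mu_m))<2^{-m}\gamma\qquad((v,v')\in P).
\end{equation}
Put \(x_m=c_mu_m\) and \(y_m=c'_mu_m^{-1}\). The units \(u_m\) commute with each
other and with \(\calD_K\), so
\begin{equation}\label{eq:anticommutation}
 x_iy_m+y_mx_i=\delta_{im}.
\end{equation}

Now set
\[
 h_m=py_mb+ay_mq\in S.
\]
By Lemma~\ref{lem:blocks}, there are disjoint finite sets \(I,J\) and probability
measures \(\lambda,\lambda'\) on them with
\begin{equation}\label{eq:absorb-blocks}
 \Bigl\|\sum_{m\in I}\lambda(m)\sigma(h_m)\xi
       -\sum_{m\in J}\lambda'(m)\sigma(h_m)\xi\Bigr\|<\varepsilon.
\end{equation}
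We show that \(x=\sum_{i\in I}x_i\) has the required properties.

First consider \(ab\). For every \(m\), the subgroup \(H'\) contains
\[
 (p+ax)y_mb+ay_m(q+xb)=h_m+a(xy_m+y_mx)b.
\]
By \eqref{eq:anticommutation}, this element is \(h_m+ab\) if \(m\in I\), and is
\(h_m\) if \(m\in J\). So \eqref{eq:mod-H} and \eqref{eq:absorb-blocks} give
\(\|\sigma(-ab)\xi-\xi\|_{H'}<\varepsilon\). Since the seminorm is invariant,
\(\|\sigma(ab)\xi-\xi\|_{H'}<\varepsilon\).

Next let \(t\in T\). For \((v,v')\in P\), the subgroup \(H'\) contains
\[
 (p+ax)v+v'(q+xb)=pv+v'q+\varphi_{v,v'}(x).
\]
Put \(z=\varphi_{v,v'}(x)\). By \eqref{eq:small-steps} and subadditivity,
\(\rho(z)<\gamma\). Hence
\[
 \|\sigma(z)\zeta_t-\zeta_t\|_\eta
 =\|(\sigma(t)-1)(\sigma(z)\xi-\xi)\|_\eta<2\gamma.
\]
Thus replacing \(pv+v'q\) by \((p+ax)v+v'(q+xb)\) changes the left side of
\eqref{eq:witness} by less than \(2\gamma\). It follows that
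\(\|\zeta_t\|_{H'}<\varepsilon\).
\end{proof}

\begin{theorem}\label{thm:additive}
Let \(S\) be a dyadic rank ring. Every strongly continuous representation of
\((S,+)\) on a Rosenthal space is trivial.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:renorm}, we may assume that the representation \(\sigma\) is
isometric. Fix \(\xi,\eta\) as above and \(t\in S\). Let \(N\in\setN\) and
\(\varepsilon>0\). Denote the matrix units of \(\Mat_{2^N}(\setZ)\) by \(e_{ij}\),
and put \(e=e_{11}\). For \(1\leq j\leq2^N\), set
\[
 a_j=te_{j1}\in Se,\qquad b_j=e_{1j}\in eS.
\]
Then \(t=\sum_ja_jb_j\).

Start with \(p=q=0\) and \(T=\varnothing\), and apply Lemma~\ref{lem:absorb} to the
pairs \((a_j,b_j)\) in turn. Since \(\calD_{>N}\) commutes with \(e\), the
conditions \(p\in Se\) and \(q\in eS\) are preserved at each step. We arrive at a
subgroup \(H=H(p,q)\) whose elements have rank at most \(2^{1-N}\), and for which
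\[
 \|\sigma(a_jb_j)\xi-\xi\|_H<\varepsilon\qquad(1\leq j\leq2^N).
\]
By invariance and the triangle inequality,
\(\|\sigma(t)\xi-\xi\|_H<2^N\varepsilon\). So there is \(\nu\in\Prob(H)\) with
\[
 |\langle(\sigma(t)-1)\sigma(\nu)\xi,\eta\rangle|<2^N\varepsilon.
\]
Therefore
\[
 \begin{aligned}
 |\langle\sigma(t)\xi-\xi,\eta\rangle|
 &\leq2^N\varepsilon+2\|\sigma(\nu)\xi-\xi\|\\
 &\leq2^N\varepsilon+2\sup_{\rk(h)\leq2^{1-N}}\|\sigma(h)\xi-\xi\|.
 \end{aligned}
\]
Let \(\varepsilon\to0\), and then \(N\to\infty\). Strong continuity gives
\(\langle\sigma(t)\xi-\xi,\eta\rangle=0\). As \(\xi\), \(\eta\) and \(t\) were
arbitrary, \(\sigma\) is trivial.
\end{proof}

\begin{corollary}\label{cor:roots}
Let \(S\) be a dyadic rank ring, and let \(e,f\in S\) be orthogonal idempotents.
Every strongly continuous representation of \(\GL(S)\) on a Rosenthal space is
trivial on \(1+eSf\).
\end{corollary}

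\begin{proof}
The map \(x\mapsto1+exf\) is a continuous homomorphism \((S,+)\to\GL(S)\).
Apply Theorem~\ref{thm:additive} to its composite with the representation.
\end{proof}

\begin{theorem}\label{thm:units}
Every strongly continuous representation of \(\GL(Q)\) on a Rosenthal space is
trivial.
\end{theorem}

\begin{proof}
The ring \(Q\) is dyadic by Lemma~\ref{lem:dyadic}. A generator
\(\iota_k(1+ae_{ij})\) of \(\E_\mu(R)\) lies in \(1+eQf\), where
\(e=\iota_k(e_{ii})\) and \(f=\iota_k(e_{jj})\). By Corollary~\ref{cor:roots}, the
kernel of the representation contains \(\E_\mu(R)\). The kernel is closed, so it is
all of \(\GL(Q)\) by Proposition~\ref{prop:density}.
\end{proof}

\section{Approximate intertwiners and extreme amenability}\label{sec:amenability}

A topological group is \emph{amenable} if each of its continuous actions on a
nonempty compact Hausdorff space preserves a regular Borel probability measure. It
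is \emph{extremely amenable} if each such action has a fixed point.

For a finite set \(Y\), we view elements of \(\Mat_{n|Y|}(R)\) as \(Y\times Y\)
matrices with entries in \(\Mat_n(R)\). A \emph{block permutation matrix} is a
permutation matrix on \(Y\) tensored with \(1_n\). Such a matrix commutes with
\(1_Y\otimes g\) for every \(g\in\Mat_n(R)\).

\begin{lemma}\label{lem:intertwiner}
Let \(g_1,\ldots,g_m\in\GL_n(R)\) and \(\varepsilon>0\). There are a nonempty
finite set \(Y\), a matrix \(X\in\GL_{n|Y|}(R)\), and block permutation matrices
\(P_1,\ldots,P_m\) such that
\[
 \rk_{n|Y|}\bigl((1_Y\otimes g_i)X-P_iXP_i^{-1}\bigr)\leq\varepsilon
 \qquad(1\leq i\leq m).
\]
\end{lemma}

\begin{proof}
Let \(\mathbb F\) be the free group on \(s_1,\ldots,s_m\), with word length
\(|\cdot|\). Let \(z\mapsto g(z)\) be the homomorphism
\(\mathbb F\to\GL_n(R)\) with \(g(s_i)=g_i\). Choose an integer \(L\geq3\) with
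\(6/L\leq\varepsilon\), and put \(M=L^2\). By residual finiteness, there is a
homomorphism \(z\mapsto\bar z\) onto a finite group \(\Gamma\) that is injective on
the ball of radius \(M\).

Let \(C\) be the additive group of functions
\(\Gamma\times\{1,\ldots,m\}\to\setZ/L\setZ\). The group \(\mathbb F\) acts on
\(C\) by \((zf)(\gamma,i)=f(\bar z^{-1}\gamma,i)\). Define \(c\in C\) by
\[
 c(\bar w,i)=|ws_i|-|w|\pmod L\qquad(|w|\leq M),
\]
and by \(c=0\) elsewhere. Then
\begin{equation}\label{eq:increment}
 (zc)(1,i)=|s_i^{-1}z|-|z|\pmod L\qquad(|z|\leq M).
\end{equation}

Put \(Y=\{1,\ldots,M\}\times C\). For \(y=(h,f)\) and \(y'=(h',f')\) in \(Y\), and
\(z\in\mathbb F\), write
\[
 y\xrightarrow{\,z\,}y'
 \qquad\text{if}\qquad h'-h=|z|\quad\text{and}\quad f'-f=zc.
\]
This forces \(|z|<M\), so we may define
\[
 X(y,y')=\sum_{z\,:\;y\xrightarrow{z}y'}g(z)\in\Mat_n(R).
\]
If \(h'<h\), then \(X(y,y')=0\). If \(h'=h\), then \(X(y,y')\) is \(1_n\) when
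\(f'=f+c\), and is zero otherwise. Thus \(X\) is triangular with respect to \(h\),
and its diagonal blocks are permutation matrices. In particular, \(X\) is
invertible.

Fix \(i\) and write \(s=s_i\). For \(f\in C\), let \([f]\in\{0,\ldots,L-1\}\)
represent \(f(1,i)\). Put
\[
 Y_i=\{(h,f)\in Y: h\leq M-L,\ 1\leq[f]\leq L-2\}.
\]
Then \(|Y\setminus Y_i|/|Y|\leq L/M+2/L=3/L\). The formula
\[
 \tau(h,f)=(h+[f],\,s^{-1}f)
\]
defines an injection \(Y_i\to Y\). Extend it to a permutation \(\tau\) of \(Y\).
We claim that
\begin{equation}\label{eq:equivariance}
 y\xrightarrow{\,z\,}y'
 \quad\Longleftrightarrow\quad
 \tau y\xrightarrow{\,s^{-1}z\,}\tau y'
 \qquad(y,y'\in Y_i,\ z\in\mathbb F).
\end{equation}

Each side of \eqref{eq:equivariance} implies that \(|z|\leq M\) and \(f'-f=zc\), so
we may assume both. By \eqref{eq:increment}, the integer \([f']-[f]\) is congruent
modulo \(L\) to \(|s^{-1}z|-|z|\), which is \(\pm1\). Since
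\(1\leq[f]\leq L-2\), this congruence is an equality. Hence
\[
 (h'+[f'])-(h+[f])-|s^{-1}z|=h'-h-|z|.
\]
So the conditions on the first coordinates are equivalent, which proves
\eqref{eq:equivariance}.

It follows that
\[
 X(y,y')=g_i\,X(\tau y,\tau y')\qquad(y,y'\in Y_i).
\]
Let \(P_i\) be the block permutation matrix of \(\tau\), so that
\((P_i^{-1}XP_i)(y,y')=X(\tau y,\tau y')\). The matrix
\(X-(1_Y\otimes g_i)P_i^{-1}XP_i\) vanishes on \(Y_i\times Y_i\). It is therefore
the sum of a matrix with at most \(n|Y\setminus Y_i|\) nonzero rows and a matrix
with at most as many nonzero columns. Its normalized rank is thus at most
\(6/L\leq\varepsilon\). Conjugating by \(P_i\) completes the proof.
\end{proof}

\begin{proposition}\label{prop:amenable}
The group \(\GL(Q)\) is amenable.
\end{proposition}

\begin{proof}
Let \(F\subseteq\GL_\mu(R)\) be finite and let \(\varepsilon>0\). Write
\(F=\{\iota_k(g_1),\ldots,\iota_k(g_m)\}\), with \(g_i\in\GL_n(R)\) and \(n=n_k\).
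Take \(Y\), \(X\) and \(P_i\) from Lemma~\ref{lem:intertwiner}, and choose
\(\ell\geq k\) with \(r=n_\ell/n\geq|Y|/\varepsilon\). Form block-diagonal matrices
\(\widetilde X,\widetilde P_i\in\GL_{nr}(R)\) from \(\lfloor r/|Y|\rfloor\) copies
of \(X\) and \(P_i\), respectively, followed by an identity block. The identity
block has relative size at most \(\varepsilon\), so
\[
 \rk_{nr}\bigl((1_r\otimes g_i)\widetilde X
 -\widetilde P_i\widetilde X\widetilde P_i^{-1}\bigr)\leq2\varepsilon.
\]

Let \(U\) and \(W\) be independent and uniformly distributed on the finite group of
block permutation matrices in \(\GL_{nr}(R)\). Let \(\nu_{F,\varepsilon}\) be the
law of \(\iota_\ell(U\widetilde XW)\). Since \(U\) commutes with
\(1_r\otimes g_i\), we have
\[
 d\bigl(\iota_k(g_i)\,\iota_\ell(U\widetilde XW),\;
 \iota_\ell(U\widetilde P_i\widetilde X\widetilde P_i^{-1}W)\bigr)
 \leq2\varepsilon.
\]
The pair \((U\widetilde P_i,\widetilde P_i^{-1}W)\) has the same law as \((U,W)\).
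Thus, for each \(g\in F\), the measures \(g\nu_{F,\varepsilon}\) and
\(\nu_{F,\varepsilon}\) have a coupling supported on pairs at distance at most
\(2\varepsilon\).

Now let \(\GL(Q)\) act continuously on a nonempty compact Hausdorff space \(K\), and
fix \(x_0\in K\). For \(\phi\in C(K)\), the function \(g\mapsto\phi(gx_0)\) is
uniformly continuous for \(d\), because \(K\) is compact and \(d\) is right
invariant. Push the measures \(\nu_{F,\varepsilon}\) forward by \(g\mapsto gx_0\),
and take a weak\(^*\) cluster point as \(F\) increases and \(\varepsilon\to0\). By
the couplings above, this probability measure is invariant under \(\GL_\mu(R)\).
Its stabilizer is closed, so it is invariant under \(\GL(Q)\) by
Proposition~\ref{prop:density}.
\end{proof}

\begin{theorem}\label{thm:main}
\MainTheoremStatement
\end{theorem}

\begin{proof}
Part (1) follows from Lemma~\ref{lem:dyadic} and Theorems~\ref{thm:additive}
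and~\ref{thm:units}. In particular, \(\GL(Q)\) is exotic. An amenable exotic group
is extremely amenable \cite[Remark~5.7]{SchneiderSolecki}, so (2) follows from
Proposition~\ref{prop:amenable}.
\end{proof}

\section{Consequences and examples}\label{sec:applications}

\subsection{Continuous rings}

The rank function of an irreducible continuous ring extends to a Sylvester matrix
rank function, as does every rank function on a regular ring. The following result
contains \cite[Theorem~1.1]{SchneiderThom}.

\begin{theorem}\label{thm:continuous-rings}
Let \(S\) be a non-discrete irreducible continuous ring. Every strongly continuous
representation of \(\GL(S)\), or of \((S,+)\), on a Rosenthal space is trivial.
\end{theorem}

\begin{proof}
If \(F\) is the centre of \(S\), then \(\mathcal M_F\) embeds unitally in \(S\)
\cite[Lemma~3.9]{SchneiderThom}. So \(S\) is dyadic, and
Theorem~\ref{thm:additive} applies to \((S,+)\).

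For \(n=2^N\), the matrix units of \(\calD\) give \(S\cong\Mat_n(S_N)\), where
\(S_N=e_{11}Se_{11}\). The ring \(S\) is unit-regular. Hence \(S_N\) is
unit-regular and has stable range one
\cite[Corollaries~4.7 and~13.23, Proposition~4.12]{Goodearl}. By Gaussian
elimination, every unit of \(S\) is a product of elementary matrices over \(S_N\)
and one matrix \(\diag(u,1,\ldots,1)\). The last matrix is within \(1/n\) of the
identity. The elementary matrices act trivially by Corollary~\ref{cor:roots}.
Letting \(N\to\infty\), we see that the kernel of the representation is dense. It
is also closed.
\end{proof}

\subsection{Tame functions}

A bounded right uniformly continuous function \(f\) on a topological group \(G\) is
\emph{tame} if its translates \(f(g\,\cdot\,)\) contain no sequence equivalent, in
the supremum norm, to the unit vector basis of \(\ell^1\). Every weakly almost
periodic function is tame. By \cite[Theorem~6.12]{GMRosenthal}, the tame functions
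are exactly the functions \(g\mapsto\langle\pi(g^{-1})\xi,\eta\rangle\), where
\(\pi\) is a strongly continuous isometric representation on a Rosenthal space.
This turns our theorem into a statement about arbitrary Banach spaces.

\begin{corollary}\label{cor:tame}
Let \(G\) be \(\GL(Q)\), \((Q,+)\), or one of the groups in
Theorem~\ref{thm:continuous-rings}. Every tame function on \(G\) is constant. In
any strongly continuous isometric representation of \(G\) on a Banach space, the
orbit of a vector that is not fixed contains a sequence equivalent to the unit
vector basis of \(\ell^1\).
\end{corollary}

\begin{proof}
The first assertion follows from the characterization just quoted. If \(\xi\) is not
fixed, then some function \(f(g)=\langle\pi(g^{-1})\xi,\eta\rangle\) is not
constant, and hence not tame. The translates of \(f\) are the images of the vectors
in the orbit of \(\xi\) under a bounded linear map. A bounded sequence whose image
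is an \(\ell^1\)-sequence is itself an \(\ell^1\)-sequence.
\end{proof}

A topological group is \emph{Rosenthal representable} if it embeds in the group of
linear isometries of a Rosenthal space, with the strong operator topology. Let
\(\mathbb U\) be the Urysohn space and \(\mathbb U_1\) the Urysohn sphere. The next
corollary answers \cite[Question~7.10]{GMAffine} and \cite[Question~7.6]{GMMore} in
the negative. It also removes the hypothesis of Roelcke uniform continuity from the
theorem of Ibarluc\'ia quoted in the introduction.

\begin{corollary}\label{cor:universal}
There is a nontrivial abelian Polish group on which every tame function is
constant. The groups \(\Homeo([0,1]^{\setN})\) and \(\Iso(\mathbb U)\) are not
Rosenthal representable. Every tame function on \(\Iso(\mathbb U_1)\) is constant.
\end{corollary}

\begin{proof}
The group \(A=(\mathcal M_{\mathbb F_2},+)\) is complete and separable, so
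Corollary~\ref{cor:tame} gives the first assertion. Each of the three named groups
contains a copy of every Polish group
\cite{Uspenskij1986,Uspenskij1990,Uspenskij2008}. Any strongly continuous
representation of one of them on a Rosenthal space therefore has a copy of \(A\) in
its kernel. The group \(\Iso(\mathbb U_1)\) is topologically simple
\cite{Uspenskij2008}, so in its case the representation is trivial.
\end{proof}

\subsection{Examples of coefficient rings}

Taking \(R\) to be a field, we find that \(\GL(\mathcal M_F)\) is extremely amenable
for every field \(F\). The case \(F=\setQ\) solves
\cite[Problem~6.1]{SchneiderThom}. The same holds over any division ring.
Theorem~\ref{thm:main} also covers \(R=\setZ\) with the rational rank. That
completion is not regular, and extreme amenability of its unit group was left
undecided in \cite[Section~7.2]{Jiang}. Finally, the weighted Bratteli completions
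considered in \cite[Section~7.3]{Jiang} are isometrically isomorphic to completions
of the form \(Q\), by \cite[Theorem~1.1]{JiangBratteli}. Both parts of
Theorem~\ref{thm:main} therefore hold for them, over every rank ring.

\end{document}
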